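\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\diam}{diam}

\title{Trees as limits of Finsler spheres with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Gromov's precompactness theorem fails for reversible Finsler manifolds if only the Ricci curvature is bounded from below. In every dimension $n$ above a universal threshold, every compact metric tree is a Gromov-Hausdorff limit of smooth reversible Finsler metrics on $\Sp^n$ with a uniform positive lower Ricci bound. Consequently, such metrics satisfy no uniform curvature-dimension condition for any choice of measure, and their limits violate the splitting theorem. The proof uses Bakry-Emery tensors of non-exact drifts, following \cite{ket}. We construct Finsler discs close to a tree that carry a drift with positive Bakry-Emery tensor, and we realize the drift by a warped product whose warping function depends on the velocity.
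\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent
In this article we ask how much of the metric geometry of a Finsler manifold $(M,F)$ is controlled by its Ricci curvature $\ric_F$. All Finsler metrics are smooth away from the zero section, strongly convex and reversible, so they induce ordinary metric spaces. The Ricci curvature is the trace of the Jacobi operator and does not involve a measure. The Bonnet-Myers theorem holds as in the Riemannian case \cite{auslander}: if $M$ is complete of dimension $n$ and $\ric_F\geq (n-1)F^2$, then $\diam M\leq\pi$.

For Riemannian manifolds the same hypothesis yields Gromov-Hausdorff precompactness \cite{gromov}. Shen \cite{shenvolume} extended this theorem to Finsler manifolds under an additional bound on the $S$-curvature, a non-Riemannian quantity attached to a measure. Ohta \cite{ohta} combined the two quantities into a weighted Ricci curvature, whose lower bounds are equivalent to the curvature-dimension condition of Lott, Sturm and Villani \cite{lottvillani, sturm}. Later comparison and convergence theorems, e.g. \cite{zhaoshen, kristalyzhao, lmo, chengliu}, likewise involve a weight, the $S$-curvature, or the deviation of the tangent norms from Euclidean norms. Counterexamples to functional inequalities in which the $S$-curvature is responsible are known for irreversible metrics \cite{lizhao}.

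To our knowledge it has remained open whether precompactness of reversible Finsler manifolds needs any such additional assumption. We show that it does.

Our starting point is Ketterer's Lagrangian calculus \cite{ket}. There the logarithm of the Jacobian along a geodesic $\gamma$ is corrected by the line integral $\phi_t=\int_0^t\alpha(\dot\gamma)$ of a $1$-form $\alpha$ that need not be exact. The corrected Jacobian is governed by
\begin{align}\label{be}
\ric^N_{F,\alpha}=\ric_F-\dot\alpha-\tfrac1N\alpha^2,
\end{align}
where the dot is the derivative along geodesics. This calculus sees only one geodesic at a time, so $\alpha$ does not even have to be linear in the velocity. Weights on the tangent bundle also appear in \cite{lmo}. We use this freedom to construct examples. First, we build Finsler discs close to a given tree on which the curvature along each geodesic decays quadratically with the distance to its ends. Then we choose a drift, geodesic by geodesic, that makes (\ref{be}) positive. Finally, we turn its line integral into true volume distortion by a warped product with a small $N$-sphere. For exact drifts on Riemannian manifolds this last step is classical \cite{lott}.

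The discs come from thin convex domains in the hyperbolic plane. In such a domain long geodesics pass exponentially close to each other. We first flatten the norms in the directions of long geodesics, and then pull these geodesics apart without changing their lengths. Here we use Busemann's construction of metrics from Crofton measures \cite{busemann}, its version for general path geometries \cite{ab}, and the description of Finsler metrics by families of distance functions due to Burago and Ivanov \cite{bi}.

The outcome is the following theorem. By the Bonnet-Myers theorem the factor $n-n_0$ in it cannot be replaced by anything larger than $n-1$.

\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. Let $n>n_0$, and let $T$ be a compact metric tree with more than one point. Then there are reversible Finsler metrics $F_i$ on $\Sp^n$ such that
\begin{align*}
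\ric_{F_i}\geq (n-n_0)\,\frac{\pi^2}{(\diam T)^2}\,F_i^2
\end{align*}
and $(\Sp^n,F_i)$ converges to $T$ in the Gromov-Hausdorff sense. In particular, the family of reversible Finsler metrics on $\Sp^n$ with $\ric_F\geq(n-1)F^2$ is not precompact.
\end{theorem}

\section{Preliminaries}
\paragraph{\textbf{Finsler manifolds}}
We refer to \cite{bcs, shenbook} for the following facts. In coordinates $(x,v)$ on $TM$ set $g_{ij}=\frac12\partial_{v^i}\partial_{v^j}F^2$. Geodesics solve $\ddot x^i+2G^i(x,\dot x)=0$, where
\begin{align}\label{spray}
G^i=\tfrac14 g^{ij}\left(v^k\partial_{x^k}\partial_{v^j}F^2-\partial_{x^j}F^2\right).
\end{align}
For a function $f$ on $TM\setminus 0$ we write $\dot f=v^i\partial_{x^i}f-2G^i\partial_{v^i}f$. The Ricci curvature is
\begin{align}\label{ric}
\ric_F=2\,\partial_{x^i}G^i-v^j\partial_{x^j}\partial_{v^i}G^i+2\,G^j\partial_{v^j}\partial_{v^i}G^i-\partial_{v^j}G^i\,\partial_{v^i}G^j.
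\end{align}
$SM$ denotes the unit tangent bundle. If $M$ has boundary with defining function $y\geq0$, the boundary is \textit{strictly convex} if $\ddot y<0$ on nonzero vectors tangent to $\partial M$. A \textit{Finsler disc} is a closed $2$-disc with a Finsler metric that is smooth up to the boundary.
\smallskip

\paragraph{\textbf{Drifts and weights}}
A \textit{weight} is a smooth function $h:TM\setminus0\to(0,\infty)$ with $h(tv)=h(v)$ for all $t\neq0$. Given $N$, it defines the drift $\alpha=N\dot h/h$. This drift is odd and $1$-homogeneous, but in general it is not the differential of a function on $M$. Its line integral satisfies $e^{\phi_t}=h(\dot\gamma(t))^N/h(\dot\gamma(0))^N$, and (\ref{be}) becomes
\begin{align*}
\ric^N_{F,h}:=\ric_F-N\,\ddot h/h.
\end{align*}

\paragraph{\textbf{Surfaces}}
On a surface we write $K$ for the restriction of $\ric_F$ to $SM$. The normal component $j$ of a Jacobi field along a unit speed geodesic solves $j''+Kj=0$. The quotient of two independent solutions therefore has Schwarzian derivative $2K$ (see also \cite{ad}). If this quotient is $\pm e^\Lambda$, then
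\begin{align}\label{schwarz}
2K=\frac{\Lambda'''}{\Lambda'}-\frac32\Big(\frac{\Lambda''}{\Lambda'}\Big)^2-\frac12(\Lambda')^2.
\end{align}

\paragraph{\textbf{Crofton measures}}
Fix $\ell>0$. A \textit{density} is a smooth function $\omega$ on $\{t\leq t'\leq t+\ell\}\subset\R^2$ with $\omega(t',t+\ell)=\omega(t,t')$. It describes a measure on unordered pairs of points of $\R/\ell\Z$. An \textit{antipodal map} is an increasing diffeomorphism $\sigma$ of $\R$ with $\sigma(\sigma(t))=t+\ell$. For $a<b<a+\ell$ we set
\begin{align*}
\Delta_\omega(a,b)=\int_{b-\ell}^a\int_a^b\omega(t,t')\,dt'dt,\qquad
\rho_{\omega,\sigma}(a)=\int_{\sigma(a)-\ell}^a\int_a^{\sigma(t)}\omega(t,t')\,dt'dt.
\end{align*}
The second domain of integration is $\{t<a<t'<\sigma(t)\}$, and $\rho_{\omega,\sigma}$ is $\ell$-periodic.

\begin{lemma}\label{crofton}
Write $\Delta=\Delta_\omega$ and $\rho=\rho_{\omega,\sigma}$. Then $\partial_1\partial_2\Delta=2\omega$, and for $b=\sigma(a)$
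\begin{align*}
\rho(a)+\rho(b)=\Delta(a,b),\qquad \rho'(a)=\partial_1\Delta(a,b),\qquad\rho'(b)=\partial_2\Delta(a,b).
\end{align*}
\end{lemma}
\begin{proof}
A pair with $b-\ell<t<a<t'<b$ contributes to $\rho(a)$ if $t'<\sigma(t)$. Written as $(t',t+\ell)$, it contributes to $\rho(b)$ if $t'>\sigma(t)$. No other pairs contribute, which proves the first identity. Next,
\begin{align*}
\partial_1\Delta(a,b)=\int_a^b\omega(a,t')\,dt'-\int_{b-\ell}^a\omega(t,a)\,dt,
\end{align*}
and for $b=\sigma(a)$ the right hand side equals $\rho'(a)$. Differentiating in $b$ gives $2\omega(a,b)$. The last identity follows from $\Delta(b,a+\ell)=\Delta(a,b)$.
\end{proof}

\paragraph{\textbf{Trees}}
A \textit{metric tree} is a geodesic metric space in which any two points are joined by a unique arc. A compact metric tree is the Gromov-Hausdorff limit of the subtrees spanned by finite nets. By inserting short edges, we can approximate these by finite trees whose vertices have degree $1$ or $3$.

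\section{Finsler discs close to a tree}

\begin{theorem}\label{disc}
There is an integer $C_0\geq1$ with the following property. For every compact metric tree $T$ and every $\delta>0$ there are a Finsler disc $(D,F)$ with strictly convex boundary and a smooth function $s:SD\to(0,\infty)$ such that, with $\bar s(v)=s(-v)$,
\begin{itemize}
\item[(i)] the Gromov-Hausdorff distance between $(D,F)$ and $T$ is less than $\delta$,
\smallskip
\item[(ii)] $\dot s=1$ and $s+\bar s<\diam T+\delta$,
\smallskip
\item[(iii)] $|K|\leq C_0\left(1/s+1/\bar s\right)^2$.
\end{itemize}
\end{theorem}

\begin{proof}
We can assume that $T$ is finite, has at least one edge, and has only vertices of degree $1$ or $3$. Denote the edge lengths by $l_e$. We work at a large scale $R\geq R(T)$ and rescale at the end. Constants $c,C>0$ and the constants in $O(\cdot)$ are \textit{universal}: they depend neither on $T$ nor on $R$.
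\medskip

\noindent\textbf{1.} \textit{A convex domain in $\Hy^2$.}
In the Klein model the tube of radius $w$ around a diameter is bounded by an ellipse with semi-axes $1$ and $\tanh w$. As $w\to\infty$, these ellipses and the circle of radius $\tanh w$ converge smoothly to the unit circle. Choose $j\in\{1,3\}$ points on the unit circle, and interpolate radial functions with a fixed partition of unity. This gives a closed curve that agrees with the corresponding ellipse near each chosen point and otherwise lies in the open disc. It has positive curvature if $w$ is large, and the sign of the curvature is the same in the Euclidean and the hyperbolic metric.

We fix such a $w$. We obtain strictly convex sets $D_1,D_3\subset\Hy^2$ such that $D_j$ consists of a compact core and $j$ half-tubes of radius $w$, whose axes are rays from the origin.

Take a copy of $D_j$ for each vertex of degree $j$. Cut the half-tube that belongs to an edge $e$ perpendicularly to its axis at distance $Rl_e/2$ from the origin, and glue the pieces according to $T$. The result $D$ is a hyperbolic disc with smooth convex boundary. By the Cartan-Hadamard theorem it embeds isometrically as a convex subset of $\Hy^2$. The axes form a copy of $T$, scaled by $R$, and every point of $D$ is within distance $C$ of it. The curvature of $\partial D$ is at least $c$, and it is universally bounded together with each of its derivatives.

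Let $U$ and $\Omega$ be the closed neighbourhoods of $D$ of radius $1$ and $2$. Both are convex. Let $\zeta:\R/\ell\Z\to\partial\Omega$ be the positively oriented arclength parametrization, and let $r_a(x)$ be the hyperbolic distance from $x$ to $\zeta(a)$. We claim that
\begin{align}\label{growth}
\left|\{a\in\R/\ell\Z: r_a(x)\leq r\}\right|\leq Cr^{3/2}\quad\mbox{for }x\in\Omega,\ r\geq1.
\end{align}
If $r\leq \frac14R\min l_e$, the ball of radius $r$ meets at most one core and three tubes, and the left hand side is at most $Cr$. For larger $r$ it is at most $\ell\leq CR\sum l_e$, which proves (\ref{growth}) for $R\geq R(T)$.
\medskip

\noindent\textbf{2.} \textit{Visual angles.}
For $x$ in the interior of $\Omega$ let $u_a=-\nabla r_a$. Let $\vartheta_a(x)$ be the angle at $\zeta(a)$ between the inner normal and the segment to $x$. As $a$ increases, $u_a(x)$ rotates with angular speed $\nu^0_x(a)=\cos\vartheta_a/\sinh r_a$. Set $\Theta^0_{ab}(x)=\int_a^b\nu^0_x$ for $a,b\in\R$. If $J$ denotes the rotation by $\pi/2$, then $\nabla_vu_a=-\coth r_a\,\langle v,Ju_a\rangle Ju_a$, and therefore
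\begin{align}\label{gradient}
\nabla\Theta^0_{ab}=\coth r_a\,Ju_a-\coth r_b\,Ju_b.
\end{align}
The equation $\Theta^0_{ab}(x)=\pi$ defines an antipodal map $b=\sigma^0_x(a)$.

We call a family of functions or vector fields on $U$ \textit{tame} if its covariant derivatives of each positive order are universally bounded. The set $U$ lies in a half-plane at distance $1$ from $\zeta(a)$ whose boundary is perpendicular to the inner normal. Hence $r_a\geq1$ and $\cos\vartheta_a\geq\tanh1$ on $U$. Since $(r_a,\vartheta_a)$ are polar coordinates, the families $r_a$, $u_a$, $\vartheta_a$, $\log\nu^0_x(a)$ and $\Theta^0_{ab}$ are tame.
\medskip

\noindent\textbf{3.} \textit{A metric that only sees short chords.}
Normalize the invariant measure on hyperbolic lines so that the measure of the lines meeting a segment is its length. Let $l(t,t')$ be the length of the chord from $\zeta(t)$ to $\zeta(t')$. On chords the measure has the density $\omega_\Hy=\frac12\partial_t\partial_{t'}l$, which is positive for $t<t'<t+\ell$.

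For $L\geq1$ choose a smooth $\chi:\R\to[0,1]$ that is $1$ on $(-\infty,2L]$ and $0$ on $[2L+1,\infty)$, and set $\omega_0=\chi(l)\,\omega_\Hy$. For $x,x'\in\Omega$ let $d_0(x,x')$ be the $\omega_0$-measure of the chords that cross the segment $[x,x']$. Then $d_0$ satisfies the triangle inequality, with equality along segments. It is the length of $[x,x']$ with respect to
\begin{align*}
F_0(v)=\frac{|v|}2\int_0^\pi\chi(l_{v,\varphi})\sin\varphi\,d\varphi,
\end{align*}
where $l_{v,\varphi}$ is the length of the chord through the base point of $v$ that makes the angle $\varphi$ with $v$.

A chord through $x$ of length greater than $2L$ has an end point with $r_a(x)>L$. By (\ref{growth}) the directions of these chords have measure at most $Ce^{-L/2}$. We fix a universal $L$ such that $\frac12|v|\leq F_0(v)\leq|v|$.

Set $\rho^0_a=d_0(\cdot,\zeta(a))$. A chord with $t<a<t'<t+\ell$ separates $x$ from $\zeta(a)$ if and only if $\Theta^0_{tt'}(x)<\pi$. Hence
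\begin{align}\label{rhozero}
\rho^0_a(x)=\rho_{\omega_0,\sigma^0_x}(a)\qquad\mbox{and}\qquad\tfrac12r_a\leq\rho^0_a\leq r_a.
\end{align}
In particular $\rho^0_a$ is smooth on $U$. Moreover $d\rho^0_a\leq F_0$ with equality at $-u_a$, so that
\begin{align}\label{drho}
d\rho^0_a=\partial_vF_0(-u_a),\qquad F_0=\max_a d\rho^0_a.
\end{align}
Chords through $U$ meet $\partial\Omega$ with $\cos\vartheta\geq\tanh1$, and only chords of length at most $2L+1$ enter $F_0$. By the implicit function theorem each derivative of $F_0$ is universally bounded on the unit vectors over $U$. Thus (\ref{drho}) shows that the family $\rho^0_a$ is tame.
\medskip

\noindent\textbf{4.} \textit{A visual measure with polynomial tails.}
Set $L_1=4L+4$, and fix $\theta_0\in(0,1)$ with $\theta_0\sinh(2L+2)<\frac12$. For $x\in U$ we claim
\begin{align}\label{far}
r_t(x)\geq L_1\ \mbox{ and }\ \angle(u_a,u_t)\leq\theta_0\quad\Longrightarrow\quad r_a(x)>2L+1.
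\end{align}
Indeed, the distance to $U$ is convex along $[x,\zeta(t)]$, so it is at most $\frac12$ up to time $2L+2$. Until that time the ray in direction $u_a$ has distance less than $1$ from $U$, and it does not reach $\partial\Omega$.

Fix a smooth function $k\geq0$ with $k(r)=0$ for $r\leq L_1$ and $k(r)=r^{-2}$ for $r\geq L_1+1$. Fix a smooth $2\pi$-periodic function $\beta\geq0$, supported in $(-\theta_0,\theta_0)+2\pi\Z$, with integral $1$ over a period. For $\eta>0$ and $x\in U$ define
\begin{align*}
B_a(x)&=\int_{\R/\ell\Z}k(\rho^0_t(x))\,\beta(\Theta^0_{ta}(x))\,dt,\\
\nu_x(a)&=\nu^0_x(a)\left(1-\eta B_a(x)\right)+\eta\,k(\rho^0_a(x)),\qquad\Theta_{ab}(x)=\int_a^b\nu_x.
\end{align*}
The number $\eta$ will be small and universal. Until it is fixed in step 5, constants do not depend on it. The total mass of $\nu_x$ is $2\pi$. For $a<b<a+\ell$ we have $\Theta_{ab}=\Theta^0_{ab}+\eta E_{ab}$, where
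\begin{align*}
E_{ab}=\int_a^{a+\ell}k(\rho^0_t)\Big[1_{(a,b)}(t)-\int_{\Theta^0_{ta}}^{\Theta^0_{tb}}\beta(\varphi)\,d\varphi\Big]dt.
\end{align*}
By (\ref{rhozero}) and tameness, the integrands of $B_a$ and $E_{ab}$, and each of their derivatives in $x$, are $O(r_t^{-2})$. Hence (\ref{growth}) shows that $B_a$ and $E_{ab}$ are universally bounded and tame. We require $\eta B_a\leq\frac12$ and $\eta|E_{ab}|<\frac\pi2$. Then $\nu_x>0$, and $\Theta_{ab}(x)=\pi$ defines an antipodal map $b=\sigma_x(a)$ that depends smoothly on $x\in U$.

This change does not affect short chords. Let $l(a,b)\leq2L+1$. If $|\Theta^0_{ab}(x)-\pi|\leq\frac\pi2$, the chord is the longest side of the triangle that it spans with $x$. So $r_a(x),r_b(x)\leq2L+1$. By (\ref{far}) the bracket in $E_{ab}(x)$ then vanishes whenever $k(\rho^0_t(x))\neq0$, and $E_{ab}(x)=0$. If $|\Theta^0_{ab}(x)-\pi|>\frac\pi2$, we use $\eta|E_{ab}|<\frac\pi2$. In both cases $\Theta_{ab}(x)-\pi$ and $\Theta^0_{ab}(x)-\pi$ have the same sign. Therefore
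\begin{align}\label{same}
\rho_{\omega_0,\sigma_x}(a)=\rho^0_a(x)\quad\mbox{for all }x\in U,\ a\in\R.
\end{align}

\noindent\textbf{5.} \textit{The new paths.}
Let $x\in U$ and $b=\sigma_x(a)$. Then $u_b=-u_a+O(\eta)$ at $x$, and (\ref{gradient}) gives
\begin{align}\label{newgradient}
\nabla\Theta_{ab}=(\coth r_a+\coth r_b)\,Ju_a+O(\eta).
\end{align}
Hence $\gamma_{ab}=\{\Theta_{ab}=\pi\}\subset U$ is a smooth curve with unit tangent
\begin{align*}
e=e(x,a)=J\nabla\Theta_{ab}/|\nabla\Theta_{ab}|=-u_a+O(\eta)=u_b+O(\eta).
\end{align*}
Since $\Theta_{b,a+\ell}=2\pi-\Theta_{ab}$, we have $e(x,b)=-e(x,a)$. The quantities $\nabla_eu_a$, $\nabla_eu_b$, $\langle Ju_a,e\rangle$ and $\langle Ju_b,e\rangle$ are $O(\eta)$. Differentiating (\ref{gradient}) we get $\nabla^2\Theta_{ab}(e,e)=O(\eta)$. So for small $\eta$ the absolute curvature of $\gamma_{ab}$ is less than the minimal curvature of $\partial D$.

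By (\ref{drho}) we have $\frac14\leq d\rho^0_a(e)\leq1$ for small $\eta$. We use $s_0=\rho^0_a$ as a parameter on $\gamma_{ab}$ and denote derivatives in $s_0$ by primes. Since $\Theta_{ab}$ and $\rho^0_a$ are tame, each such derivative of a tame function is universally bounded. By (\ref{same}) and Lemma \ref{crofton},
\begin{align}\label{sum}
\bar s_0:=\rho^0_b=\Delta_{\omega_0}(a,b)-s_0\quad\mbox{on }\gamma_{ab}.
\end{align}
Moreover $s_0,\bar s_0\geq\frac12$.

Along $\gamma_{ab}$ write $\nu:=\nu_x(a)=P+\eta k(s_0)$ with $P=\nu^0_x(a)(1-\eta B_a)$. The function $\log P$ is tame, and its derivative in direction $e$ is $-\coth r_a+O(\eta)$. For small $\eta$ this gives
\begin{align*}
P'\leq-\tfrac12P,\qquad|P^{(j)}|\leq CP\ \ (j\leq3),\qquad ce^{-2s_0}\leq P\leq Ce^{-s_0}.
\end{align*}
We now fix $\eta$ so small that all previous requirements hold, and that $\eta(k+|k'|)\leq\frac14P$ whenever $s_0\leq L_1+1$. In this range $\nu'\leq-\nu/5$. For $s_0\geq L_1+1$ we have $\nu=P+\eta s_0^{-2}$, hence $\nu'\leq-2\nu/s_0$, and $s_0^3P\leq C\nu$. In both ranges
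\begin{align*}
-(\log\nu)'\geq\frac1{10s_0},\qquad|(\log\nu)^{(j)}|\leq Cs_0^{-j}\quad(j=1,2,3).
\end{align*}
By symmetry the same estimates hold for $\nu_x(b)$ as a function of $\bar s_0$. Because of (\ref{sum}), the function $\Lambda=\log\left(\nu_x(b)/\nu_x(a)\right)$ satisfies
\begin{align}\label{lambda}
\Lambda'\geq\frac1{10}\Big(\frac1{s_0}+\frac1{\bar s_0}\Big),\qquad|\Lambda^{(j)}|\leq C\Big(\frac1{s_0}+\frac1{\bar s_0}\Big)^j\quad(j=1,2,3).
\end{align}

\noindent\textbf{6.} \textit{The Finsler metric.}
Let $\epsilon>0$ be small, depending on $T$ and $R$. Set $\omega=\omega_0+\epsilon\,\omega_\Hy$ and $\rho_a(x)=\rho_{\omega,\sigma_x}(a)$. By (\ref{same}), $\rho_a(x)\to\rho^0_a(x)$ smoothly on $U\times\R/\ell\Z$ as $\epsilon\to0$.

Fix $x$, and consider the closed curve $p(a)=d\rho_a(x)$ in $T^*_xU$. Let $b=\sigma_x(a)$, and let $m(a)=d\Theta_{ab}(x)$ be the differential in $x$ with $a$ and $b$ frozen. Differentiating $\Theta_{a,\sigma_x(a)}(x)=\pi$ gives $\partial_a\sigma_x(a)=\nu_x(a)/\nu_x(b)$ and $d_x\sigma_x(a)=-m(a)/\nu_x(b)$. With Lemma \ref{crofton} we obtain
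\begin{align*}
\partial_ap=-\frac{2\,\omega(a,b)}{\nu_x(b)}\,m,\qquad\partial_am=\nu_x(a)\,d\Lambda.
\end{align*}
Here $\omega(a,b)>0$, $m\neq0$ and $m(e)=0$, while $d\Lambda(e)>0$ by (\ref{lambda}). So $p$ is a regular curve whose curvature vanishes nowhere. By (\ref{newgradient}) its tangent turns exactly once. Hence $p$ is an embedded convex curve with positive curvature. Differentiating the first identity of Lemma \ref{crofton} in $x$ and using the last one, we find $p(b)=-p(a)$. Therefore the support function
\begin{align*}
F=\max_a d\rho_a
\end{align*}
is a smooth, strongly convex and reversible Finsler metric on $U$.

The vector $e(x,a)$ is annihilated by $\partial_ap$, and $p(a)(e)>0$ for small $\epsilon$. Thus $F(e)=d\rho_a(e)$. Since $d\rho_a\leq F$ everywhere, the curves $\gamma_{ab}$ are $F$-geodesics with arclength parameter $\rho_a$. The Gauss map of $p$ is a diffeomorphism, so $(x,a)\mapsto e/F(e)$ identifies $U\times\R/\ell\Z$ with $SU$. In particular every $F$-geodesic is part of some $\gamma_{ab}$, and $\partial D$ is strictly convex for $F$ by step 5.

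Under this identification we define $s(x,a)=\rho_a(x)$. Then $\dot s=1$, $\bar s=\rho_b(x)$, and
\begin{align}\label{total}
s+\bar s=\Delta_\omega(a,b)=d_0(\zeta(a),\zeta(b))+\epsilon\,l(a,b).
\end{align}

\noindent\textbf{7.} \textit{Curvature.}
Varying $a$ and $b$ in $\gamma_{ab}$ gives two Jacobi fields $Y_a$ and $Y_b$. The equation $\Theta_{ab}=\pi$ yields $d\Theta_{ab}(Y_a)=\nu_x(a)$ and $d\Theta_{ab}(Y_b)=-\nu_x(b)$. The quotient of their normal components is therefore $-e^\Lambda$. So $K$ is given by (\ref{schwarz}), with derivatives taken in $s$.

The curves $\gamma_{ab}$ and the function $\Lambda$ do not depend on $\epsilon$, and $s\to s_0$ smoothly. As $\epsilon\to0$, $K$ thus converges uniformly to the same expression with derivatives in $s_0$. By (\ref{lambda}) this expression is bounded in absolute value by $C(1/s_0+1/\bar s_0)^2$. Hence (iii) holds for small $\epsilon$ with a universal $C_0$.
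\medskip

\noindent\textbf{8.} \textit{Distances.}
At a point of an axis with distance at least $C$ from the vertices, $F_0$ is computed as in an infinite tube of radius $w+2$. So the unit tangent of the axis has a universal $F_0$-length $\lambda\in[\frac12,1]$ there. The segment between two points of the embedded tree passes, in the correct order, within distance $C$ of every vertex between them. Since $d_0$ is additive along segments, $d_0$ differs on the embedded tree from $\lambda R$ times the distance of $T$ by at most $C$ times the number of vertices. Hence $(D,d_0/\lambda R)\to T$ as $R\to\infty$.

By (\ref{drho}), $F\to F_0$ uniformly as $\epsilon\to0$. Since $D$ is convex, the distance of $(D,F)$ converges uniformly to $d_0$. By (\ref{total}), $s+\bar s\leq\diam(D,d_0)+5$ for small $\epsilon$. We choose $R$ large, then $\epsilon$ small, and divide $F$ and $s$ by $\lambda R$. This gives (i) and (ii), and (iii) is invariant under scaling.
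\end{proof}

\begin{corollary}\label{weighted}
Let $N>8C_0$. The disc in Theorem \ref{disc} carries a weight $h$ with
\begin{align*}
\ric^N_{F,h}\geq(N-8C_0)\frac{\pi^2}{(\diam T+\delta)^2}\,F^2.
\end{align*}
\end{corollary}
\begin{proof}
The function $l=s+\bar s$ is constant along geodesics. Set $S=\sin(\pi s/l)$, which is positive and even on $SD$. From $\sin\pi t\leq4t(1-t)$ we get $1/s+1/\bar s\leq4/(lS)$. Hence $K\geq-2C_0(\pi/l)^2S^{-2}$. Let $h=S^\mu$ with $\mu=1-4C_0/N\geq\frac12$. On $SD$ we obtain
\begin{align*}
K-N\frac{\ddot h}h\geq\frac{\pi^2}{l^2}\Big(N\mu^2+\frac{N\mu(1-\mu)-2C_0}{S^2}\Big)\geq\frac{\pi^2}{l^2}N\mu^2\geq\frac{\pi^2}{l^2}(N-8C_0).
\end{align*}
The claim follows from (ii).
\end{proof}

\section{Warped products}
\noindent
In this section $N\geq2$ is an integer and $\kappa>0$. We convert a lower bound for $\ric^N_{F,h}$ on a disc into a lower bound for the unweighted Ricci curvature of a closed manifold. Constants may now depend on the given metric and weight.

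Let $B$ be a manifold. We consider Finsler metrics on $B\times\R^N$ that are invariant under the Euclidean motions of $\R^N$. We write the square of such a metric as $\Phi(v,z)$ with $v\in TB$ and $z\in\R^N$, and we call $\Phi$ a \textit{profile}. Its Ricci curvature is denoted by $\ric_\Phi(v,z)$. Both depend on $z$ only through $|z|$. For $\epsilon>0$ a profile defines a Finsler metric on $B\times\Sp^N$ by
\begin{align*}
F_{\Phi,\epsilon}^2(v,u)=\Phi(v,z),\qquad\mbox{where }u\in T\Sp^N,\ |z|=\epsilon|u|.
\end{align*}

\begin{proposition}\label{warped}
For every profile we have
\begin{align}\label{split}
\ric_{F_{\Phi,\epsilon}}(v,u)=\ric_\Phi(v,z)+(N-1)\,\epsilon^{-2}|z|^2.
\end{align}
If $\Phi=F^2(v)+h^2(v)|z|^2$ near $\{z=0,\,v\neq0\}$ for a Finsler metric $F$ and a weight $h$ on $B$, then $\ric_\Phi(v,0)=\ric^N_{F,h}(v)$.
\end{proposition}
\begin{proof}
By continuity we can assume $u\neq0$ in (\ref{split}). Write $\Phi=\Psi(v,|z|^2)$. Strong convexity gives $\partial_2\Psi>0$. For any Riemannian metric $\bar g$ on the fibre consider the Lagrangian $\Psi(v,q)$ with $q=\bar g(u,u)$. The Euler-Lagrange equation in the fibre is $\nabla_t(\partial_2\Psi\,u)=0$. Hence $\nabla_tu=Pu$ for a scalar $P$, and $\dot q=2Pq$. The Euler-Lagrange equations then determine $\dot v$ and $P$ as functions of $(x,v,q)$ that do not depend on $\bar g$. So the spray has the components
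\begin{align*}
G^i(x,v,q)\qquad\mbox{and}\qquad\tfrac12\bar\Gamma^a_{bc}u^bu^c-\tfrac12P(x,v,q)\,u^a.
\end{align*}
In normal coordinates $w$ for $\bar g$ we have $q=\sum(u^a)^2+O(|w|^2)$ and $\bar\Gamma=O(|w|)$. Each term of (\ref{ric}) contains at most one derivative in the position. At $w=0$ the Ricci curvature therefore differs from the one for a flat fibre only by the terms with derivatives of $\bar\Gamma$. These add up to $\ric_{\bar g}(u)$. For $\bar g=\epsilon^2g_{\Sp^N}$ this is (\ref{split}).

For the second claim set $\psi=\dot h/h$. The spray of $\Phi$ has the components $G^i_F+O(|z|^2)$ and $\psi z^a+O(|z|^3)$. Inserting these into (\ref{ric}) at $z=0$ gives $\ric_F-N\dot\psi-N\psi^2=\ric^N_{F,h}$.
\end{proof}

\begin{lemma}\label{profile}
Let $B$ be compact, possibly with boundary, with a Finsler metric $F$ and a weight $h$. Let $g$ be a Riemannian metric and $h_0$ a positive smooth function on $B$. Then there is a profile $\Phi\geq F^2$ that equals $F^2+h^2|z|^2$ near $\{z=0,\,v\neq0\}$, and that equals $g+h_0^2|z|^2$ over every point where $F^2=g$ and $h=h_0$.
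\end{lemma}
\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $\tau>0$ set $\chi_\pm=\chi(\pm\tau\log(|z|/|v|_g))$ and
\begin{align*}
\Phi=F^2+h_0^2|z|^2+\chi_+\,(h^2-h_0^2)|z|^2+\chi_-\,(|v|_g^2-F^2).
\end{align*}
This function is $2$-homogeneous and even in $v$ and in $z$. It is quadratic near $v=0$ and has the required form near $z=0$, so it is smooth away from the origin.

On the support of $\chi_+$ we have $|z|\leq e^{-1/\tau}|v|_g$, and on the support of $\chi_-$ we have $|v|_g\leq e^{-1/\tau}|z|$. Every derivative of a cutoff carries a factor $\tau$. So up to an error $O(\tau)$ the Hessian of $\Phi$ in $(v,z)$ is block diagonal with the blocks
\begin{align*}
(1-\chi_-)\,\partial_v^2F^2+2\chi_-\,g\qquad\mbox{and}\qquad2\left((1-\chi_+)h_0^2+\chi_+h^2\right)I.
\end{align*}
It is positive definite for small $\tau$. Finally, $\Phi(v,z)\geq\Phi(v,0)=F^2(v)$, since $\Phi$ is convex and even in $z$.
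\end{proof}

To obtain a closed manifold the fibres have to shrink to points over the boundary. We prepare this by making the data Riemannian there.

\begin{proposition}\label{collar}
Let $(D,F)$ be a Finsler disc with strictly convex boundary, and let $h$ be a weight with $\ric^N_{F,h}>\kappa F^2$. Then there are a Finsler metric $\tilde F$ on $D$ and a weight $\tilde h$ on the interior of $D$ such that $\ric^N_{\tilde F,\tilde h}>\kappa\tilde F^2$ in the interior, and such that in suitable collar coordinates $(\theta,y)$
\begin{align*}
\tilde F^2=dy^2+(1-y)^2d\theta^2\quad\mbox{and}\quad\tilde h=\sqrt y\qquad\mbox{near }\partial D=\{y=0\}.
\end{align*}
The distance of $\tilde F$ can be made arbitrarily close to the distance of $F$.
\end{proposition}
\begin{proof}
\textbf{1.} Let $\theta$ be the $F$-arclength on $\partial D$. Choose collar coordinates such that $\partial_vF(\partial_\theta)=d\theta$ on $\partial D$, and extend $y$ to a smooth function that is positive in the interior. On the collar set $g=dy^2+(1-y)^2d\theta^2$ and $Q=g-F^2$. We write $\dot y=dy(v)$, and all estimates below are for unit vectors. Both $Q$ and $\partial_vQ$ vanish where $y=\dot y=0$. Hence
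\begin{align}\label{Q}
Q=O(y+\dot y^2),\qquad\partial_vQ=O(y+|\dot y|).
\end{align}

For a constant $\lambda\in[0,1]$ the function $F_\lambda^2=F^2+\lambda Q$ is the square of a Finsler metric for which $\partial D$ has unit speed. The Euler-Lagrange covector $\frac d{d\theta}\partial_vF_\lambda^2-\partial_xF_\lambda^2$ of the boundary curve therefore has the form $c_\lambda\,dy$, and $c_\lambda$ is affine in $\lambda$. By (\ref{spray}), $\ddot y=-\frac12c_\lambda g_\lambda^{yy}$ on $\partial_\theta$. Since $\partial D$ is strictly convex for $F$ and for $g$, all $c_\lambda$ are positive. Consequently there is $y_0>0$ such that for every $F_\lambda$
\begin{align}\label{convex}
\ddot y\leq-c+C|\dot y|\quad\mbox{on }\{y\leq y_0\}.
\end{align}

\noindent\textbf{2.} We first let the weight vanish on the boundary. For $\tau>0$ set $f(y)=\sqrt{y/(y+\tau)}$ and $A=f'/f=\tau/(2y(y+\tau))$. Then $-f''/f=-A'-A^2\geq A/(2y)$, and
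\begin{align*}
\ric^N_{F,fh}-\ric^N_{F,h}\geq NA\Big(\frac{\dot y^2}{2y}-\ddot y-C|\dot y|\Big).
\end{align*}
After decreasing $y_0$, independently of $\tau$, the right hand side is nonnegative for $y\leq y_0$ by (\ref{convex}). For $y\geq y_0$ it is $O(\tau)$. We fix $\tau$ such that $\ric^N_{F,fh}>\kappa F^2$ in the interior. Then $fh=\sqrt y\,h_1$ with a weight $h_1$ that is smooth up to the boundary.
\medskip

\noindent\textbf{3.} Let $\delta\in(0,1)$ and $y_1\in(0,y_0)$. Choose a slowly varying function of $\log y$, denoted $\lambda(y)\in[0,1]$, with $\lambda=1$ near $0$, $\lambda=0$ for $y\geq y_1$, $|\lambda'|\leq\delta/y$ and $|\lambda''|\leq\delta/y^2$. Define
\begin{align*}
\tilde F^2=F^2+\lambda(y)\,Q,\qquad\tilde h=\sqrt y\,e^u,\qquad u=(1-\lambda(y))\log h_1.
\end{align*}
We only have to check the curvature bound for $0<y\leq y_1$. Set $W=(y+\dot y^2)/y^2\geq1/y$. The following constants do not depend on $\delta$ and $y_1$.

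By (\ref{spray}) the spray of $\tilde F$ is $G_\lambda+\lambda'Z$. Here $G_\lambda$ is the spray of $F_\lambda$ with frozen $\lambda$, and
\begin{align*}
Z^i=\tfrac14g_\lambda^{ij}\left(\dot y\,\partial_{v^j}Q-Q\,\partial_{x^j}y\right)
\end{align*}
is smooth in $(x,v,\lambda)$. By (\ref{Q}), $Z$ and $\partial_\lambda Z$ are $O(y+\dot y^2)$, and their first derivatives in $v$ are $O(y+|\dot y|)$. Insert this spray into (\ref{ric}). The terms without derivatives of $\lambda$ are bounded, and so is the coefficient of $\lambda'$. The coefficients of $\lambda''$ and $(\lambda')^2$ are $O(y+\dot y^2)$. Therefore
\begin{align}\label{c1}
\ric_{\tilde F}\geq-C-C\delta W.
\end{align}

From now on dots refer to $\tilde F$. By (\ref{convex}), $\ddot y\leq-c+C|\dot y|+C\delta yW$. Hence
\begin{align}\label{c2}
\frac{\dot y^2}{4y^2}-\frac{\ddot y}{2y}\geq cW-C\sqrt W-C\delta W.
\end{align}
For a smooth function $\xi(x,v,\lambda)$ we have $\dot\xi=\xi_1+\lambda'\left(\dot y\,\partial_\lambda\xi-2Z^i\partial_{v^i}\xi\right)$ with a smooth function $\xi_1(x,v,\lambda)$. So $\dot u=u_1+\lambda'u_2$, where $u_2$ and $\partial_\lambda u_2$ are $O(y+|\dot y|)$. Applying the same rule to $u_1$ and $u_2$ gives
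\begin{align}\label{c3}
|\dot u|\leq C+C\delta\sqrt W,\qquad|\ddot u|\leq C+C\delta W.
\end{align}
By (\ref{c1}), (\ref{c2}) and (\ref{c3}),
\begin{align*}
\ric^N_{\tilde F,\tilde h}&=\ric_{\tilde F}+N\Big(\frac{\dot y^2}{4y^2}-\frac{\ddot y}{2y}-\frac{\dot y}y\,\dot u-\ddot u-\dot u^2\Big)\\
&\geq(c-C\delta)W-C\sqrt W-C.
\end{align*}
We fix $\delta$ with $C\delta\leq c/2$. Since $W\geq1/y_1$, the right hand side exceeds $\kappa$ for all small $y_1$.
\medskip

\noindent\textbf{4.} On $\{y\leq y_1\}$ both $F$ and $\tilde F$ are at least $(1-Cy_1)|d\theta|$, and both are at most $1+Cy_1$ on $\partial_\theta$. Consider the retraction of $D$ that replaces $y$ by $\max(y,y_1)$ in the collar. It moves points by at most $Cy_1$, and it is $(1+Cy_1)$-Lipschitz from either metric to the other. So the two distances differ by $O(y_1)$.
\end{proof}

\begin{theorem}\label{closing}
Let $(D,F)$ be a Finsler disc with strictly convex boundary, and let $h$ be a weight with $\ric^N_{F,h}>\kappa F^2$. Then $(D,F)$ is a Gromov-Hausdorff limit of reversible Finsler metrics on $\Sp^{N+2}$ whose Ricci curvature is greater than $\kappa$ on unit vectors.
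\end{theorem}
\begin{proof}
\textbf{1.} It suffices to approximate the disc $(D,\tilde F)$ of Proposition \ref{collar}. Choose $y_2\in(0,\frac15)$ with $2/(5y_2)>\kappa$, so small that $\tilde F$ and $\tilde h$ have the stated form on $\{y\leq3y_2\}$. Let $g$ be a Riemannian metric on $D$ that equals $\tilde F^2$ there. Apply Lemma \ref{profile} on $B=\{y\geq y_2\}$ to $\tilde F$, $\tilde h$, $g$ and $h_0=\sqrt y$. The resulting profile $\Phi$ equals $g+y|z|^2$ for $y\leq3y_2$, and we extend it by this formula to the interior of $D$.

Let $\chi(y)\geq0$ be a cutoff that is $1$ for $y\leq y_2$ and $0$ for $y\geq2y_2$. Set
\begin{align*}
\Phi_\epsilon=\Phi+\epsilon^2\chi(y)\frac{dy^2}{4y},\qquad M=\left\{(x,w)\in D\times\R^{N+1}:|w|^2=y(x)\right\}.
\end{align*}
Identify $D$ with the unit disc. Then $y/(1-|x|^2)$ is smooth and positive, so $M$ is diffeomorphic to $\Sp^{N+2}$. The map $(x,w)\mapsto(x,w/|w|)$ identifies $M\cap\{y>0\}$ with $\{y>0\}\times\Sp^N$, and we equip this set with $F_\epsilon=F_{\Phi_\epsilon,\epsilon}$. For $y\leq y_2$ we have
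\begin{align*}
F_\epsilon^2=dy^2+(1-y)^2d\theta^2+\epsilon^2|dw|^2,\qquad y=|w|^2.
\end{align*}
In the coordinates $(\theta,w)$ this is a smooth Riemannian metric across $w=0$. Hence $F_\epsilon$ is a reversible Finsler metric on $M$.
\medskip

\noindent\textbf{2.} For $y\leq y_2$ the metric is the doubly warped product $dt^2+f_1^2d\theta^2+f_2^2g_{\Sp^N}$. Here $f_1=1-y$, $f_2=\epsilon\sqrt y$, and $dy/dt=2\sqrt{y/E}$ with $E=\epsilon^2+4y$. Its curvature operator is diagonal, with the eigenvalues
\begin{gather*}
-\frac{f_1''}{f_1}=\frac{2\epsilon^2}{(1-y)E^2},\qquad-\frac{f_2''}{f_2}=\frac4{E^2},\\
-\frac{f_1'f_2'}{f_1f_2}=\frac2{(1-y)E},\qquad\frac{1-(f_2')^2}{f_2^2}=\frac4{\epsilon^2E}.
\end{gather*}
All of them are positive, and each Ricci eigenvalue contains the second or the third as a summand. If $\epsilon^2\leq y_2$, the Ricci curvature is therefore at least $2/E>\kappa$.
\medskip

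\noindent\textbf{3.} Over the compact set $B$ we have $\Phi_\epsilon\to\Phi$ smoothly. By Proposition \ref{warped}, $\ric_\Phi>\kappa\Phi$ where $z=0$. So there is $z_0>0$ such that for small $\epsilon$ we have $\ric_{\Phi_\epsilon}>\kappa$ on unit vectors with $|z|\leq z_0$, and $\ric_{\Phi_\epsilon}\geq-C$ on all unit vectors. For $|z|\geq z_0$ the last term in (\ref{split}) is at least $z_0^2/\epsilon^2$. Hence $\ric_{F_\epsilon}>\kappa F_\epsilon^2$ over $B$ for small $\epsilon$.
\medskip

\noindent\textbf{4.} The projection $(M,F_\epsilon)\to(D,\tilde F)$ is onto and $1$-Lipschitz, because $\Phi_\epsilon\geq\tilde F^2$. Its fibres have diameter $O(\epsilon)$. For a unit vector $w_0$ the section $x\mapsto(x,\sqrt{y(x)}\,w_0)$ pulls $F_\epsilon^2$ back to $\tilde F^2+\epsilon^2\chi\,(d\sqrt y)^2$. For each small $y'>0$ this converges to $\tilde F^2$ uniformly on $\{y\geq y'\}$, and the rest of the section lies within distance $y'+\epsilon\sqrt{y'}$ of that part. Letting $\epsilon\to0$ and then $y'\to0$ shows $(M,F_\epsilon)\to(D,\tilde F)$.
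\end{proof}

\section{Geometric consequences}

\begin{proof}[Proof of Theorem \ref{main}]
Set $n_0=8C_0+3$ and $N=n-2$, so that $N-8C_0=n-n_0+1$. Let $\kappa=(n-n_0)\pi^2/(\diam T)^2$. For small $\delta$ the weighted disc of Corollary \ref{weighted} satisfies $\ric^N_{F,h}>\kappa F^2$. By Theorem \ref{closing} there is a reversible Finsler metric on $\Sp^n$ with Ricci curvature greater than $\kappa$ and Gromov-Hausdorff distance less than $2\delta$ from $T$. We let $\delta\to0$. The last statement is contained in the next corollary.
\end{proof}

\begin{corollary}[Failure of precompactness]\label{packing}
Let $n>n_0$ and $0<r<\pi\sqrt{(n-n_0)/(n-1)}$. For every $k$ there is a reversible Finsler metric on $\Sp^n$ with $\ric_F\geq(n-1)F^2$ that contains $k$ points with mutual distances greater than $r$. In particular, this family of metrics is not precompact in the Gromov-Hausdorff topology.
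\end{corollary}
\begin{proof}
Approximate the star with $k\geq2$ edges of length $\frac\pi2\sqrt{(n-n_0)/(n-1)}$, and take points close to its leaves. A precompact family is uniformly totally bounded.
\end{proof}

\begin{corollary}
Let $n>n_0$, $K'\in\R$ and $N'\in(1,\infty)$. There is a reversible Finsler metric on $\Sp^n$ with $\ric_F\geq(n-1)F^2$ that does not satisfy the condition $CD(K',N')$ for any finite measure of full support.
\end{corollary}
\begin{proof}
The diameter is at most $\pi$. Under $CD(K',N')$ the Bishop-Gromov inequality \cite{sturm} bounds the cardinality of an $r$-separated set in terms of $K'$, $N'$ and $r$. This contradicts Corollary \ref{packing} for large $k$.
\end{proof}

The splitting theorem of Cheeger and Colding \cite{cc} for limits of Riemannian manifolds has no counterpart for the unweighted Finsler Ricci curvature, not even a topological one.

\begin{corollary}
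Let $n>n_0$. Every proper metric tree is a pointed Gromov-Hausdorff limit of reversible Finsler metrics of positive Ricci curvature on $\Sp^n$. In particular, such a limit can contain a line without being homeomorphic to a product with $\R$. Moreover, compact limits with a uniform positive lower Ricci bound can have infinite Hausdorff dimension.
\end{corollary}
\begin{proof}
Closed balls in a proper tree are compact trees, so the first claim follows from Theorem \ref{main} by a diagonal argument. The union of three rays with a common origin gives the second claim. For the third, take the completion of the rooted tree in which every vertex of level $j$ has $j+2$ children at distance $2^{-j}$. It is compact. The uniform measure on its ends gives balls of radius $2^{-j}$ a mass of at most $1/j!$, so the Hausdorff dimension is infinite.
\end{proof}

\begin{remark}
We have not computed $n_0$. The construction does not decide whether precompactness holds in low dimensions. It also gives no lower bound for the flag curvature, so the corresponding question for that curvature is not settled here.
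\end{remark}

\end{document}
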